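\documentclass[11pt]{amsart}
\usepackage{mathtools,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{introthm}{Theorem}
\newtheorem{introqst}[introthm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\title[Generators and regular abelian subalgebras]{The generator problem for $C^*$-algebras with a regular abelian subalgebra}
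\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the crossed product of every minimal action of a countable group on an infinite compact metrizable space is singly generated. No comparison, freeness, amenability or dimension hypothesis is needed. We also prove single generation for all unital, simple, separable $C^*$-algebras which are generated by the unitary normalizers of a maximal abelian subalgebra, or which have a Cartan subalgebra with finite-dimensional spectrum. In contrast, there is a simple AH algebra with a Cartan subalgebra which is not finitely generated, and there is a free action of an infinite abelian group whose crossed product is not finitely generated.
\end{abstract}

\maketitle

\section{Introduction}

The generator problem on Kadison's list (see \cite{Ge}) asks whether one operator suffices to generate any von Neumann algebra with separable predual. Long before its recent positive solution \cite{OpenAI}, Popa settled it for $\mathrm{II}_1$ factors with a Cartan subalgebra \cite{Popa}. These include the factors arising from free, ergodic, probability measure preserving actions.

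The corresponding question for unital, simple, separable $C^*$-algebras (\cite[Question~1.2]{TW}, \cite[Problem~XCVI]{STW}) has a negative answer, by a theorem of Elliott, Li and Niu \cite{ELNcounter}. It therefore matters which of the standard constructions produce singly generated algebras. This paper determines how much of Popa's theorem holds for $C^*$-algebras.

\begin{introqst}\label{qst}
Is every unital, simple, separable $C^*$-algebra with a Cartan subalgebra singly generated? Is every crossed product of a minimal action on an infinite compact metrizable space singly generated?
\end{introqst}

We answer the first question in the negative and the second in the positive.

\begin{introthm}\label{intro:crossed}
Let a countable discrete group $G$ act minimally on an infinite compact metrizable space $X$. Then the full crossed product $C(X)\rtimes G$ is singly generated, and hence so is $C(X)\rtimes_r G$.
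\end{introthm}

Before stating the more general results behind this theorem, we recall what was known.

\subsection{Earlier results on single generation}
Thiel and Winter \cite{TW} proved that unital, separable, $\mathcal Z$-stable $C^*$-algebras are singly generated, extending work of Olsen and Zame \cite{OZ}. The same conclusion holds for separable AF algebras \cite{Thiel} and for $C^*$-algebras of countable graphs \cite{CGW}. By adapting the method of \cite{OpenAI}, Elliott, Li and Niu \cite{ELNcomparison} obtained it for all unital, simple, separable $C^*$-algebras with a trace and strict comparison by traces; see also \cite{Ma}.

Three recent papers bear directly on Question~\ref{qst}. Bouwen, Castillejos and Curda \cite{BCC} carried Shen's approach to $\mathrm{II}_1$ factors \cite{Shen} over to $C^*$-algebras containing a regular copy of the continuous functions on the Cantor space. They require a simple intermediate algebra with a unique trace and with strict or dynamical comparison. Elliott, Li and Niu \cite{ELNcrossed} proved single generation for free minimal actions of $\Z^d$, using Rokhlin towers, Cuntz comparison of open sets and stable rank one. Li, Niu and Ruzicka \cite{LNR} treated simple, unital AH algebras with diagonal maps.

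The arguments in \cite{BCC,ELNcrossed} build matrix structure outside a remainder of small trace, and then use comparison to move the remainder into that structure. A general minimal action need not have an invariant measure, and its crossed product can fail strict comparison even when $G=\Z$ \cite{GK}.

\subsection{The generator problem with a regular abelian subalgebra}
An abelian subalgebra $C(X)$ is \emph{regular} if its normalizers generate the ambient $C^*$-algebra. Normalizers induce partial homeomorphisms of $X$, and unitary normalizers induce global ones (see \S\ref{sec:normalizers}). Our main theorem is the following.

\begin{introthm}\label{intro:main}
Let $A$ be a unital, separable $C^*$-algebra, and let $C(X)\subseteq A$ be a regular abelian subalgebra containing the unit. Suppose that one of the following holds:
\begin{enumerate}
\item $X$ is infinite and the unitary normalizers act minimally on $X$;
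\item some infinite group acts on $X$ with the marker property, through homeomorphisms induced by unitary normalizers;
\item $X$ has finite covering dimension and every orbit of the normalizers in $X$ is infinite.
\end{enumerate}
Then $A$ is generated by two self-adjoint elements, one of which lies in $C(X)$. In particular, $A$ is singly generated.
\end{introthm}

For simple algebras this gives two $C^*$-analogues of Popa's theorem (Corollary~\ref{cor:simple}). It applies to twisted \'etale groupoids with compact, finite-dimensional unit space and no finite orbits (Corollary~\ref{cor:groupoid}). It also covers the crossed products, amalgamated free products and tensor products listed in the introduction of \cite{BCC}, the $\Z^d$-actions of \cite{ELNcrossed}, and the AH algebras of \cite{LNR}.

The proof uses neither traces nor the results of \cite{OpenAI}. Its starting point is that, for a suitable partition of $X$, the remainder can be moved explicitly. Let $G$ act minimally and let $w$ be a bump function supported in an open set $U$. Choose $g_1,\dots,g_n\in G$ so that every point is moved into $\{w=1\}$ by some $g_i$, and assign $x$ to the first $i$ for which $w(g_ix)$ exceeds a threshold $t_i$. If the thresholds are \emph{distinct}, the boundaries of this partition are moved into pairwise disjoint level sets of $w$, however much they overlap in $X$.

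We call the resulting structure a thin cover. It allows a normalizer to be recovered from a bounded number of elements of $\overline{C_0(U)A}$, and the bound does not depend on $U$. As in \cite{Shen,BCC}, infinitely many generators can then be stored in smaller and smaller pieces of the algebra, with each stage encoding the data needed to read the next.

The theorem gives existence of a generator; we make no claim about density of generators, that is, about the generator rank of \cite{Thiel}. Actions on finite sets, whose crossed products include all group $C^*$-algebras, are also outside its scope.

\subsection{Algebras which are not finitely generated}
The hypotheses above cannot simply be dropped.

\begin{introthm}\label{intro:sharp}
\leavevmode
\begin{enumerate}
\item There is a unital, simple, separable AH algebra which has a Cartan subalgebra and is not finitely generated.
\item There is a free action of $\bigoplus_{\mathbb N}\Z/2$ on a compact metrizable space whose crossed product is not finitely generated.
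\end{enumerate}
\end{introthm}

By part (1), neither the word ``unitary'' in Theorem~\ref{intro:main}(1) nor the dimension hypothesis in Theorem~\ref{intro:main}(3) can be removed. By part (2), minimality cannot be replaced by freeness in Theorem~\ref{intro:crossed}. Both examples are variants of Villadsen's second construction \cite{Villadsen}, whose use as an obstruction to generation is due to \cite{ELNcounter}. Together with Theorem~\ref{intro:main}, the first example gives a simple algebra which has Cartan subalgebras, but none with finite-dimensional spectrum (Corollary~\ref{cor:notcrossed}).

\section{Preliminaries}

In this section and the next, $A$ is a unital, separable $C^*$-algebra and $C(X)\subseteq A$ is an abelian subalgebra containing the unit. Thus $X$ is compact and metrizable.

\subsection{Normalizers}\label{sec:normalizers}
An element $n\in A$ is a \emph{normalizer} if $nC(X)n^*$ and $n^*C(X)n$ are contained in $C(X)$. In that case $n^*n,nn^*\in C(X)$, and we put
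\[
\dom(n):=\{n^*n>0\},\qquad \ran(n):=\{nn^*>0\}.
\]
By \cite[Proposition~1.6]{Kumjian} or \cite[Proposition~4.7]{Renault}, there is a unique homeomorphism $\alpha_n\colon\dom(n)\to\ran(n)$ with
\begin{equation}\label{eq:alpha}
n^*fn=(f\circ\alpha_n)\,n^*n\qquad(f\in C(X)),
\end{equation}
where the right-hand side is zero off $\dom(n)$. We write $\cP$ for the set of all $\alpha_n$.

The set $\cP$ is closed under composition and inverses. It is closed under restriction to open sets, because $\alpha_{nf}$ is the restriction of $\alpha_n$ to $\{f\neq0\}$. If two normalizers $n,n'$ have disjoint ranges, then
\begin{equation}\label{eq:orth}
n^*fn'=0\qquad(f\in C(X)).
\end{equation}
If their domains are disjoint as well, it follows that $n+n'$ is a normalizer inducing $\alpha_n\cup\alpha_{n'}$.

The \emph{saturation} of $S\subseteq X$ is $[S]:=\bigcup_{\gamma\in\cP}\gamma(S\cap\dom\gamma)$. The \emph{orbit} of $x$ is $[\{x\}]$, and an open set $U$ is \emph{full} if $[U]=X$.

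\begin{rmk}\label{rmk:shrink}
Let $O$ be open and $C\subseteq[O]$ compact. Then there is an open set $O_0$ with $\overline{O_0}\subseteq O$ and $C\subseteq[O_0]$. Indeed, $O$ is an increasing union of open sets with closure in $O$, and their saturations are open. The same holds for saturation under a group of homeomorphisms.
\end{rmk}

The following lemma is the only place where regularity enters the proof of Theorem~\ref{intro:main}.

\begin{lemma}\label{lem:intertwine}
If $C(X)$ is regular, then $A$ is generated by a sequence $(a_j)_j$ with the following property: for every $j$ and every $k\in C(X,\R)$, there is $k'\in C(X,\R)$ with $ka_j=a_jk'$.
\end{lemma}

\begin{proof}
Every normalizer $n$ is a limit of elements $nf$ with $f\in C_c(\dom(n))$. By separability, countably many such elements generate $A$. Given $a=nf$ and $k$, choose $k'\in C(X,\R)$ agreeing with $k\circ\alpha_n$ on the support of $f$. By \eqref{eq:alpha},
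\[
(ka-ak')^*(ka-ak')=|f|^2\,(k\circ\alpha_n-k')^2\,n^*n=0.\qedhere
\]
\end{proof}

\subsection{Towers and markers}

\begin{defn}
A \emph{tower of height $L$} consists of an open set $O\subseteq X$, called its \emph{base}, and maps $\gamma_1,\dots,\gamma_L\in\cP$ with domain $O$, such that $\gamma_1=\mathrm{id}_O$ and the \emph{levels} $\gamma_l(O)$ are pairwise disjoint.
\end{defn}

\begin{lemma}\label{lem:cone}
Let $O'$ be the base of a tower of height $L$, and let $O$ be open with $\overline O\subseteq O'$. Then there is a $^*$-homomorphism $\Phi\colon C_0(O)\otimes M_L\to A$ which maps diagonal matrices into $C(X)$ and satisfies $\Phi(f\otimes e_{11})=f$.
\end{lemma}

\begin{proof}
Choose normalizers $n_l$ inducing $\gamma_l$, with $n_1\in C(X)_+$. After multiplying them on the right by strictly positive functions, we have $n_l^*n_l=1$ on $O$. By \eqref{eq:orth}, $n_l^*n_{l'}=0$ for $l\ne l'$. So $\Phi(f\otimes e_{ll'}):=n_lfn_{l'}^*$ has the required properties.
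\end{proof}

\begin{defn}[see \cite{Gutman,Szabo}]
An action $G\curvearrowright X$ has the \emph{marker property} if, for every finite $F\subseteq G$, there is an open set $O$ such that $GO=X$ and the sets $gO$, $g\in F$, are pairwise disjoint.
\end{defn}

\subsection{Covering dimension}
We use two classical facts about a compact metrizable space $Y$ with $\dim Y\le d$; see \cite[Theorem~VI.1]{HW} and \cite{Ostrand}.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} The maps which omit the value $0$ form a dense open subset of $C(Y,\R^{d+1})$.
\item\label{D2} Every open cover of $Y$ has a finite open refinement which is a union of $d+1$ families of pairwise disjoint sets.
\end{enumerate}
The first has the following standard consequence.

\begin{lemma}\label{lem:generalposition}
Suppose that $\dim X\le d$, and let $\beta_1,\dots,\beta_n\in\cP$. For a dense set of $f\in C(X,\R)$, the following holds: for every $x\in X$, the function $f$ vanishes at no more than $d$ points of the set $\{\beta_i(x): x\in\dom\beta_i\}$.
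\end{lemma}

\begin{proof}
Fix indices $i_0,\dots,i_d$. The points at which $\beta_{i_0},\dots,\beta_{i_d}$ are defined and take distinct values form an open set. It is a countable union of compact sets $C$ for which $\beta_{i_0}(C),\dots,\beta_{i_d}(C)$ are pairwise disjoint. For such a $C$, the linear map
\[
C(X,\R)\to C(C,\R^{d+1}),\qquad f\mapsto(f\circ\beta_{i_0},\dots,f\circ\beta_{i_d}),
\]
is surjective by Tietze's theorem, and hence open. By \ref{D1}, the functions $f$ whose image omits $0$ form a dense open set. Now apply Baire's theorem.
\end{proof}

\section{$C^*$-algebras with a regular abelian subalgebra}

We first isolate a covering condition which implies single generation, and then verify it in the three situations of Theorem~\ref{intro:main}.

\subsection{Thin covers}

\begin{defn}\label{def:thin}
Let $U\subseteq X$ be open and $m\ge0$. A \emph{thin cover of order $m$ over $U$} is a finite family $(\gamma_i)_{i\in I}$ in $\cP$, together with a partition $I=I_0\sqcup\dots\sqcup I_m$, such that
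\begin{enumerate}[label=(\roman*)]
\item the domains of the $\gamma_i$ cover $X$, and their ranges lie in $U$;
\item the maps indexed by $I_0$ have pairwise disjoint domains;
\item for each $c\ge1$, the maps indexed by $I_c$ have pairwise disjoint ranges.
\end{enumerate}
A \emph{row over $U$} is an element of the closed right ideal $\overline{C_0(U)A}$.
\end{defn}

The size of $I$ is unrestricted. In the next lemma, the number of rows depends only on the order.

\begin{lemma}\label{lem:decode}
Suppose that there is a thin cover of order $m$ over $U$. Then there are $k\in C(X,\R)$ and rows $r_0,\dots,r_m$ over $U$ with the following property. If $x\in A$ and $k'\in A_{sa}$ satisfy $kx=xk'$, then
\[
x\in C^*(1,\,k,\,k',\,r_0,\dots,r_m,\,r_0x,\dots,r_mx).
\]
\end{lemma}

\begin{proof}
Choose normalizers $n_i$ inducing $\gamma_i$, and a partition of unity $(\varphi_i)_{i\in I}$ with $\varphi_i\in C_c(\dom\gamma_i)$. Put
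\[
v_i:=n_i\varphi_i,\qquad r_c:=\sum_{i\in I_c}v_i .
\]
These are rows over $U$, since $v_iv_i^*\in C_0(U)$. By \eqref{eq:orth} and condition (iii),
\[
s:=\sum_{i\in I_0}v_i^*v_i+\sum_{c=1}^m r_c^*r_c=\sum_{i\in I}\varphi_i^2\,n_i^*n_i ,
\]
which is a strictly positive function on $X$.

By (ii), there is $k\in C(X,\R)$ taking pairwise distinct constant values $\lambda_i$ on the sets $\supp\varphi_i$, $i\in I_0$. Thus $v_ik=\lambda_iv_i$ for $i\in I_0$. Choose polynomials $\chi_i$ with $\chi_i(\lambda_j)=\delta_{ij}$ for $i,j\in I_0$.

Let $x$ and $k'$ be as in the statement, and let $B$ be the $C^*$-algebra displayed there. For $i\in I_0$,
\[
v_i=r_0\chi_i(k)\in B,\qquad v_ix=r_0\chi_i(k)x=(r_0x)\chi_i(k')\in B.
\]
Hence $B$ contains $s$, and also
\[
sx=\sum_{i\in I_0}v_i^*(v_ix)+\sum_{c=1}^m r_c^*(r_cx).
\]
As $s$ is invertible, $x\in B$.
\end{proof}

\begin{defn}\label{def:admissible}
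A collection $\cU$ of open subsets of $X$ is \emph{admissible of order $m$} if
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} for every $L$, the closure of some $U\in\cU$ lies in the base of a tower of height $L$;
\item\label{A2} for every $U\in\cU$, there are $U',U''\in\cU$ whose closures are disjoint and lie in $U$;
\item\label{A3} there is a thin cover of order $m$ over every $U\in\cU$.
\end{enumerate}
\end{defn}

\subsection{Obtaining single generation}
There are two steps. We first generate $A$ by one function and a bounded number of rows. We then use a tower to pack all of these into two self-adjoint elements.

\begin{prop}\label{prop:rows}
Suppose that $C(X)$ is regular and that $\cU$ is admissible of order $m$. Put $N:=4m+5$. For every $U\in\cU$, there are $k\in C(X,\R)$ and rows $y_1,\dots,y_N$ over $U$ such that $A=C^*(1,k,y_1,\dots,y_N)$.
\end{prop}

\begin{proof}
Put $P_0:=U$. By \ref{A2}, we can successively choose $U_j,P_j\in\cU$ whose closures are disjoint and lie in $P_{j-1}$. The open sets $P_{j-1}\setminus\overline{P_j}$ are pairwise disjoint, and the $j$th one contains $\overline{U_j}$. Hence there is a positive $f\in C_0(U)$ with $f=2^{-j}$ on $U_j$ for all $j\ge1$.

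Let $k_j$ and $r_{j,0},\dots,r_{j,m}$ be given by Lemma~\ref{lem:decode} for $U_j$. Let $(a_j)_j$ be as in Lemma~\ref{lem:intertwine}, and choose $k_j'\in C(X,\R)$ with $k_ja_j=a_jk_j'$. Enumerate the $N-1=4(m+1)$ elements
\[
r_{j,c},\qquad r_{j,c}k_{j+1},\qquad r_{j,c}k_j',\qquad r_{j,c}a_j\qquad(0\le c\le m)
\]
as $y_{j,1},\dots,y_{j,N-1}$. They are rows over $U_j$, so $fy_{j,i}=2^{-j}y_{j,i}$. Choose $\varepsilon_j>0$ with $\varepsilon_j\|y_{j,i}\|\le2^{-j}$ for all $i$, and define
\[
y_i:=\sum_{j=1}^\infty\varepsilon_jy_{j,i}\quad(i<N),\qquad y_N:=f,\qquad k:=k_1 .
\]
Then $y_1,\dots,y_N$ are rows over $U$. Let $B:=C^*(1,k,y_1,\dots,y_N)$.

If a continuous function $\chi$ equals $1$ at $2^{-j}$ and vanishes at $2^{-j'}$ for all $j'\neq j$, then $\chi(f)y_i=\varepsilon_jy_{j,i}$ for $i<N$. So $B$ contains every $y_{j,i}$.

Suppose that $k_j\in B$, as is the case for $j=1$. Since $k_{j+1}$ and $k_j'$ commute with $k_j$, Lemma~\ref{lem:decode} with $k'=k_j$ gives $k_{j+1},k_j'\in B$. The same lemma with $k'=k'_j$ then gives $a_j\in B$. By induction, $B$ contains every $a_j$, and so $B=A$.
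\end{proof}

To recover the terms of a sum, we separate them using the spectrum of a fixed self-adjoint element $h$. Say that $x\in A$ is \emph{carried by} a compact set $S\subseteq\R^2$ if $f(h)xg(h)=0$ for all $f,g\in C_c(\R)$ such that $\supp f\times\supp g$ is disjoint from $S$. In that case $x^*$ is carried by the reflection of $S$ in the diagonal.

\begin{lemma}\label{lem:carriers}
If $x_1,\dots,x_n$ are carried by pairwise disjoint compact sets $S_1,\dots,S_n$, then each $x_i$ lies in $C^*(1,h,x_1+\dots+x_n)$.
\end{lemma}

\begin{proof}
Choose finitely many $f_a\in C_c(\R)$ which sum to $1$ on the spectrum of $h$, with supports so small that each rectangle $\supp f_a\times\supp f_b$ meets at most one $S_i$. Then $x_i$ is the sum of the elements $f_a(h)(x_1+\dots+x_n)f_b(h)$ over those rectangles which meet $S_i$.
\end{proof}

\begin{thm}\label{thm:criterion}
Suppose that $C(X)$ is regular in $A$ and that there is an admissible collection of some order. Then $A=C^*(h,y)$ for some $h\in C(X,\R)$ and $y\in A_{sa}$.
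\end{thm}

We will place the rows of Proposition~\ref{prop:rows} on different levels of a tower, labelled by large values of $h$. To keep the rows apart from their adjoints, we first have to move their right supports to where $|h|$ is small. Two further copies of the tower serve this purpose.

\begin{proof}
Let $\cU$ be admissible of order $m$, and put $N:=4m+5$ and $L:=3N$. Apply \ref{A1} and Lemma~\ref{lem:cone} with height $3L$. This gives $U\in\cU$, an open set $O\supseteq\overline U$, and a $^*$-homomorphism
\[
\Phi\colon C_0(O)\otimes M_L\otimes M_3\to A
\]
which maps diagonal matrices into $C(X)$ and satisfies $\Phi(f\otimes e_{11}\otimes e_{11})=f$. Let $k,y_1,\dots,y_N$ be given by Proposition~\ref{prop:rows} for this $U$.

Choose positive contractions $\zeta,w\in C_0(O)$ with $\zeta=1$ on $U$ and $w\zeta=\zeta$. Define
\[
h_0:=\sum_{l=1}^L(l+2)\,w\otimes e_{ll},\qquad h:=\Phi\bigl(h_0\otimes(e_{11}-e_{22})\bigr)\in C(X,\R).
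\]
Note that $\|h\|\le M:=L+2$. Choose continuous functions $\theta,\eta\colon\R\to[0,1]$ such that $\theta$ is $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$, while $\eta$ is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put
\begin{gather*}
s_1:=\Phi(\theta(h_0)\otimes e_{21}),\qquad s_2:=\Phi(\theta(h_0)\otimes e_{32}),\\
t_l:=\Phi(\zeta\otimes e_{l1}\otimes e_{11})\qquad(1\le l\le L).
\end{gather*}
From each $y_i$ we form three rows over $U$:
\[
y_i^0:=y_i\bigl(1-\eta(h)-\eta(-h)\bigr),\qquad y_i^-:=y_i\,\eta(-h)s_2^*,\qquad y_i^+:=y_i\,\eta(h)s_1^*s_2^*.
\]
We have $s_2^*s_2=\theta(-h)^2$, $(s_2s_1)^*(s_2s_1)=\theta(h)^4$ and $\eta\theta=\eta$. Therefore
\begin{equation}\label{eq:reassemble}
y_i=y_i^0+y_i^-s_2+y_i^+s_2s_1 .
\end{equation}
Enumerate these $3N=L$ rows as $x_1,\dots,x_L$, and put $z_l:=t_lx_l$. Since $\zeta x_l=x_l$,
\begin{equation}\label{eq:moveback}
x_1=z_1,\qquad x_l=t_l^*z_l\quad(2\le l\le L).
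\end{equation}
The second generator is
\[
y:=k+z+z^*,\qquad\text{where}\quad z:=s_1+s_2+\sum_{l=2}^Lt_l+\sum_{l=1}^Lz_l .
\]

\begin{claim}
The algebra $B:=C^*(1,h,y)$ contains $k$, $s_1$, $s_2$, $t_2,\dots,t_L$ and $z_1,\dots,z_L$.
\end{claim}

\begin{proof}[Proof of claim]
For $f,g\in C_c(\R)$, we have
\begin{align*}
f(h)\,k\,g(h)&=k\,(fg)(h),\\
f(h)s_1g(h)&=\Phi\bigl(f(-h_0)\theta(h_0)g(h_0)\otimes e_{21}\bigr),\\
f(h)s_2g(h)&=f(0)\,\Phi\bigl(\theta(h_0)g(-h_0)\otimes e_{32}\bigr),\\
f(h)t_l&=f(l+2)\,t_l,\qquad t_lg(h)=g(3)\,t_l .
\end{align*}
Moreover, $x_lg(h)=0$ whenever $g$ vanishes on $[-2,2]$. For the rows $y_i^0$ this holds because $1-\eta(t)-\eta(-t)=0$ for $|t|\ge2$. For the rows $y_i^\pm$ it holds because $s_2^*g(h)=g(0)s_2^*$. Thus we have the following carriers:
\[
\begin{array}{c|l}
\text{element}&\text{carried by}\\ \hline
k&\{(t,t):|t|\le M\}\\[2pt]
s_1&\{(-t,t):\tfrac12\le t\le M\}\\[2pt]
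s_2&\{0\}\times[-M,-\tfrac12]\\[2pt]
t_l\ (2\le l\le L)&\{(l+2,3)\}\\[2pt]
z_l\ (1\le l\le L)&\{l+2\}\times[-2,2]
\end{array}
\]
These sets, together with the reflections of all but the first, are pairwise disjoint. The claim follows from Lemma~\ref{lem:carriers}.
\end{proof}

By \eqref{eq:moveback} and \eqref{eq:reassemble}, $B$ contains $y_1,\dots,y_N$. It also contains $1$ and $k$, so $B=A$. Finally, $h+M+1$ is invertible, and so $A=C^*(h+M+1,\,y)$.
\end{proof}

\subsection{Arranging thin covers for group actions}
The next lemma takes the place of comparison. It is essential here that the maps are defined on all of $X$.

\begin{lemma}\label{lem:threshold}
Let a group $G$ act on $X$ by homeomorphisms belonging to $\cP$, and let $U$ be an open set with $GU=X$. Then there is a thin cover of order $1$ over $U$.
\end{lemma}

\begin{proof}
By Remark~\ref{rmk:shrink} and compactness, there are a continuous function $w\colon X\to[0,1]$ vanishing off $U$ and elements $g_1,\dots,g_n\in G$ such that every $x\in X$ satisfies $w(g_ix)=1$ for some $i$. Choose pairwise disjoint open intervals $J_1,\dots,J_n\subseteq(0,1)$ and points $t_i\in J_i$. Define open sets
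\begin{align*}
V_i&:=\{x: w(g_ix)>t_i\text{ and }w(g_jx)<t_j\text{ for all }j<i\},\\
W_i&:=\{x:w(g_ix)\in J_i\}.
\end{align*}
These sets cover $X$. Indeed, if $x$ lies in no $W_i$, then $w(g_ix)\ne t_i$ for all $i$, so $x\in V_i$ for the least $i$ with $w(g_ix)>t_i$.

The $V_i$ are pairwise disjoint, and $g_iV_i\subseteq U$. The sets $g_iW_i=w^{-1}(J_i)$ are pairwise disjoint subsets of $U$. So we may let $I_0$ index the maps $g_i|_{V_i}$, and $I_1$ the maps $g_i|_{W_i}$.
\end{proof}

\begin{prop}\label{prop:groups}
Let a group $G$ act on $X$ by homeomorphisms belonging to $\cP$. Suppose either that $X$ is infinite and the action is minimal, or that $G$ is infinite and the action has the marker property. Then the collection $\cU$ of open sets $U$ with $GU=X$ is admissible of order $1$.
\end{prop}

\begin{proof}
Condition \ref{A3} is Lemma~\ref{lem:threshold}.

In the minimal case, $\cU$ consists of all non-empty open sets. Every $G$-orbit is dense, hence infinite, so every point has a neighbourhood with $L$ pairwise disjoint translates. This gives \ref{A1}. There are no isolated points, since finitely many translates of such a point would cover $X$. This gives \ref{A2}.

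Now assume the marker property. Applying it to a set of $L$ group elements containing the identity, and using Remark~\ref{rmk:shrink}, gives \ref{A1}. For \ref{A2}, let $U\in\cU$, and choose a finite set $E\subseteq G$ with $E^{-1}U=X$. Choose $g\in G$ with $E\cap Eg=\emptyset$, and let $O$ be given by the marker property for $E\cup Eg$. The open sets $U\cap EO$ and $U\cap EgO$ are disjoint. Every $G$-orbit contains a point $x\in O$, and both $Ex$ and $Egx$ meet $U$. Hence both sets belong to $\cU$. Shrinking them by Remark~\ref{rmk:shrink} gives \ref{A2}.
\end{proof}

\subsection{Arranging thin covers in finite dimensions}
For partially defined maps, the edges of the domains create further boundaries, which cannot be separated by choosing thresholds. In finite dimensions, general position bounds their overlap instead.

\begin{lemma}\label{lem:findimcover}
Suppose that $\dim X\le d$. Then there is a thin cover of order $d(d+1)$ over every full open set $U$.
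\end{lemma}

\begin{proof}
Choose $\gamma_1,\dots,\gamma_n\in\cP$ with ranges in $U$, and compact sets $K_i\subseteq\dom\gamma_i$ covering $X$. Choose $f_i\in C(X,\R)$ with $f_i>0$ on $\gamma_i(K_i)$ and $f_i<0$ off $\ran\gamma_i$. These conditions are open, so by \ref{D1} we may assume that at most $d$ of the $f_i$ vanish at any point. Put $Z_i:=\{f_i=0\}$ and
\[
V_i:=\gamma_i^{-1}(\{f_i>0\})\setminus\bigcup_{j<i}\gamma_j^{-1}(\{f_j\ge0\}).
\]
The sets $\gamma_j^{-1}(\{f_j\ge0\})$ are compact and cover $X$. Hence the $V_i$ are open and pairwise disjoint, and together with the sets $\gamma_i^{-1}(Z_i)$ they cover $X$. Let $I_0$ index the maps $\gamma_i|_{V_i}$.

Every point has a neighbourhood meeting at most $d$ of the $Z_i$. By \ref{D2}, $X$ is covered by finite families $\mathcal Y_0,\dots,\mathcal Y_d$, each consisting of pairwise disjoint open sets $Y$ which meet at most $d$ of the $Z_i$. List the indices $i$ with $Y\cap Z_i\neq\emptyset$ as $i(Y,1),i(Y,2),\dots$.

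For fixed $c\in\{0,\dots,d\}$ and $e\in\{1,\dots,d\}$, consider the restrictions
\[
\gamma_i|_{\gamma_i^{-1}(Y)},\qquad Y\in\mathcal Y_c,\quad i=i(Y,e),
\]
omitting those $Y$ for which $i(Y,e)$ is undefined. Their ranges are pairwise disjoint. As $(c,e)$ varies, their domains cover $\bigcup_i\gamma_i^{-1}(Z_i)$. These are the remaining $d(d+1)$ families.
\end{proof}

The towers are supplied by the marker argument of Gutman \cite{Gutman} and Szab\'o \cite{Szabo}. We include a proof, since our maps are only partially defined and may have fixed points.

\begin{lemma}\label{lem:findimtower}
Suppose that $\dim X\le d$ and that every orbit is infinite. For every full open set $U$ and every $L$, there is a tower of height $L$ whose base is full and whose levels lie in $U$.
\end{lemma}

\begin{proof}
The space $X$ is covered by the domains of finitely many maps in $\cP$ with range in $U$. These maps are injective, so every orbit meets $U$ in infinitely many points. Consequently, $X$ is covered by compact sets $C_1,\dots,C_n$ with the following property. For each $C_j$, there are maps
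\[
\delta_{c,l}\in\cP\qquad(0\le c\le dL,\ 1\le l\le L)
\]
with a common domain containing $C_j$, and with pairwise disjoint ranges in $U$.

We construct, by induction on $j$, a tower of height $L$ with levels in $U$ whose base has saturation containing $C_1\cup\dots\cup C_j$. For $j=0$, take the empty tower. Let $(O;\gamma_1,\dots,\gamma_L)$ be such a tower for $j-1$, and let $\delta_{c,l}$ be the maps chosen for $C_j$.

By Remark~\ref{rmk:shrink}, there is a compact set $K\subseteq O$ with $C_1\cup\dots\cup C_{j-1}\subseteq[K]$. Choose $f\in C(X,\R)$ which is strictly positive on $K$, strictly negative off $O$, and satisfies the conclusion of Lemma~\ref{lem:generalposition} for the maps $\gamma_{l'}^{-1}\delta_{c,l}$. Put
\[
O_0:=\{f>0\},\qquad T:=\bigcup_{l=1}^L\gamma_l(\{f\ge0\}),\qquad R_c:=\bigcap_{l=1}^L\delta_{c,l}^{-1}(X\setminus T).
\]
The set $T$ is compact, so each $R_c$ is open.

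We check that $C_j\subseteq[O_0]\cup\bigcup_cR_c$. Let $x\in C_j\setminus[O_0]$. If $\delta_{c,l}(x)\in T$, then $\delta_{c,l}(x)=\gamma_{l'}(p)$ for some $l'$ and some $p$ with $f(p)\geq0$. As $p$ lies in the orbit of $x$, we must have $f(p)=0$. By the choice of $f$, there are at most $d$ such points $p$. So at most $dL$ of the distinct points $\delta_{c,l}(x)$ lie in $T$. There are $dL+1$ values of $c$, and therefore $x\in R_c$ for one of them.

Now take the tower with base and maps
\[
O_0\cup\bigcup_c\delta_{c,1}(R_c),\qquad
\gamma_l|_{O_0}\cup\bigcup_c\bigl(\delta_{c,l}\delta_{c,1}^{-1}\bigr)\big|_{\delta_{c,1}(R_c)}\quad(1\le l\le L).
\]
The sets $\gamma_l(O_0)$ are pairwise disjoint and lie in $T$, while the sets $\delta_{c,l}(R_c)$ are pairwise disjoint and avoid $T$. Hence these maps belong to $\cP$ and form a tower with levels in $U$. The saturation of its base contains $C_1\cup\dots\cup C_j$, which completes the induction.
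\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
By Theorem~\ref{thm:criterion}, it suffices to find an admissible collection; the element $h+iy$ then generates $A$. In cases (1) and (2), use Proposition~\ref{prop:groups}.

In case (3), take all full open sets. Condition \ref{A3} is Lemma~\ref{lem:findimcover}. Condition \ref{A1} follows from Lemma~\ref{lem:findimtower} and Remark~\ref{rmk:shrink}. For \ref{A2}, apply Lemma~\ref{lem:findimtower} with $L=2$. Both levels of the resulting tower are full, and we shrink them by Remark~\ref{rmk:shrink}.
\end{proof}

\subsection{Examples}
Single generation passes to quotients, so we state the following corollaries for universal completions.

\begin{cor}\label{cor:crossed}
Let a countable discrete group $G$ act on a unital, separable $C^*$-algebra $D$. Suppose that the centre of $D$ contains an invariant unital subalgebra $C(X)$ for which one of the following holds:
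\begin{enumerate}
\item $X$ is infinite and $G\curvearrowright X$ is minimal;
\item $G$ is infinite and $G\curvearrowright X$ has the marker property;
\item $X$ is finite-dimensional and $G\curvearrowright X$ has no finite orbits.
\end{enumerate}
Then the full crossed product $D\rtimes G$ is singly generated.
\end{cor}

\begin{proof}
The elements of the unitary group of $D$ and the canonical unitaries $u_g$ normalize $C(X)$, and together they generate $D\rtimes G$. Apply Theorem~\ref{intro:main}.
\end{proof}

The case $D=C(X)$ of (1) is Theorem~\ref{intro:crossed}. The same proof applies to twisted crossed products. Next we record the two analogues of Popa's theorem.

\begin{cor}\label{cor:simple}
Let $A$ be a unital, simple, separable $C^*$-algebra, and let $C(X)\subseteq A$ be a unital subalgebra with $X$ infinite. Then $A$ is singly generated in either of the following cases:
\begin{enumerate}
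\item $A$ is generated by the unitary normalizers of $C(X)$;
\item $C(X)$ is regular and $X$ is finite-dimensional.
\end{enumerate}
If $C(X)$ is maximal abelian, then $X$ need not be assumed infinite.
\end{cor}

\begin{proof}
Let $S$ be the set of unitary normalizers in case (1), and the set of all normalizers in case (2). It is closed under products and adjoints, so its span is dense in $A$.

Let $O\subsetneq X$ be open and invariant under $\alpha_n$ for all $n\in S$. For $n\in S$ and $f\in C_0(O)$, we have $(nf)(nf)^*\in C_0(O)$, so $nf\in\overline{C_0(O)A}$. Hence $\overline{C_0(O)A}$ is a two-sided ideal. It is proper, since it is annihilated by any state extending evaluation at a point outside $O$. Therefore $O=\emptyset$.

Thus every orbit of $S$ is dense, and in particular infinite, and Theorem~\ref{intro:main} applies. If $C(X)$ is maximal abelian and $X$ is finite, then $A$ is a matrix algebra.
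\end{proof}

Case (1) includes the simple, unital AH algebras with diagonal maps of \cite{LNR}. Such an algebra is generated by the images of the permutation matrices and the diagonal unitaries, and these normalize the limit of the diagonal subalgebras.

\begin{cor}\label{cor:groupoid}
Let $\mathcal G$ be a second countable, locally compact, Hausdorff, \'etale groupoid with compact, finite-dimensional unit space and no finite orbits. Then $C^*(\mathcal G,\Sigma)$ is singly generated for every twist $\Sigma$ over $\mathcal G$.
\end{cor}

\begin{proof}
Compactly supported sections over open bisections normalize $C(\mathcal G^{(0)})$, span a dense subalgebra, and induce the action of $\mathcal G$ on its unit space. Apply Theorem~\ref{intro:main}(3).
\end{proof}

\begin{rmk}
The hypotheses of Theorem~\ref{intro:main} persist when $A$ is enlarged by countably many further normalizers of $C(X)$. So if $A$ satisfies them, then every $C^*$-tensor product of $A$ with a unital, separable $C^*$-algebra is singly generated. So is the full free product of $A$, amalgamated over $C(X)$, with countably many unital, separable $C^*$-algebras in which $C(X)$ is regular. For the corresponding classes in \cite{BCC}, this removes all assumptions on traces and comparison.
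\end{rmk}

\section{$C^*$-algebras which are not finitely generated}

Both parts of Theorem~\ref{intro:sharp} come from one characteristic class computation, in the spirit of \cite{Villadsen,ELNcounter}. We use real projective spaces, so that the bundles involved arise from finite covering maps.

Put $d_n:=2n\cdot9^n$. Let $X_0$ be a point and $X_n:=X_{n-1}\times\R P^{d_n}$. Let $\ell_n$ be the tautological real line bundle over $\R P^{d_n}$, and $L_n:=\ell_n\otimes\C$. Pullbacks along coordinate projections are omitted from the notation.

\begin{lemma}\label{lem:obstruction}
Let $E_n$ be Hermitian vector bundles over $X_n$ with $E_0=\C$, $\rank E_n\le3^n$ and
\[
E_n=(E_{n-1}\otimes L_n)\oplus F_n,
\]
where $F_n$ is a non-zero bundle over $X_{n-1}$. Let $A_n$ be the $C^*$-algebra of sections of $\End(E_n)$, and let $A=\varinjlim A_n$ for some unital, injective connecting maps. Then $A$ is not finitely generated.
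\end{lemma}

\begin{proof}
Fix $m\ge1$ and put $\rho:=\rank E_m$.

\begin{claim}
For $n>m$ and self-adjoint $a_1,\dots,a_m\in A_n$, there is a unital completely positive map $\psi\colon A_n\to M_\rho$ with $\psi(a_i^2)=\psi(a_i)^2$ for all $i$.
\end{claim}

\begin{proof}[Proof of claim]
Fix a point $x_*\in X_m$, and let $Z_j\subseteq X_j$ be its preimage, for $m\le j\le n$. Over $Z_n$ we have $E_n=P\oplus Q$, where
\[
P=\C^\rho\otimes L_{m+1}\otimes\dots\otimes L_n,\qquad Q=\bigoplus_{j=m+1}^nF_j\otimes L_{j+1}\otimes\dots\otimes L_n .
\]
Each $L_j\otimes L_j$ is trivial. So, as real vector bundles,
\[
\Hom(P,Q)^{\oplus m}\cong\bigoplus_{j=m+1}^nG_j\otimes_\R\ell_j ,
\]
where $G_j:=(F_j\otimes L_{m+1}\otimes\dots\otimes L_{j-1})^{\oplus m\rho}$ is pulled back from $Z_{j-1}$. Its real rank is $r_j=2m\rho\rank F_j\le d_j$.

Put $t_j:=w_1(\ell_j)$. The ring $H^*(Z_j;\Z/2)$ is a free module over $H^*(Z_{j-1};\Z/2)$ with basis $1,t_j,\dots,t_j^{d_j}$. The top Stiefel--Whitney class of $G_j\otimes_\R\ell_j$ is
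\[
t_j^{r_j}+w_1(G_j)\,t_j^{r_j-1}+\dots+w_{r_j}(G_j).
\]
Its product with a non-zero class from $H^*(Z_{j-1};\Z/2)$ is non-zero, as one sees from the coefficient of $t_j^{r_j}$. By induction, the top Stiefel--Whitney class of $\Hom(P,Q)^{\oplus m}$ is non-zero. Thus every section of this bundle vanishes somewhere.

The off-diagonal corners of $a_1,\dots,a_m$ form such a section. So there is $x\in Z_n$ for which the fibre $P_x$ is invariant under every $a_i(x)$. Let $\psi$ be evaluation at $x$ followed by compression to $P_x$.
\end{proof}

Now let $a_1,\dots,a_m\in A$ be self-adjoint, and choose self-adjoint elements $a_i^{(n)}\in A_n$ converging to $a_i$. Apply the claim to these tuples, and extend the resulting maps to $A$ by Arveson's theorem. A point-norm cluster point is a unital completely positive map $\psi\colon A\to M_\rho$ with $\psi(a_i^2)=\psi(a_i)^2$ for all $i$. It is therefore multiplicative on $C^*(1,a_1,\dots,a_m)$.

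Since $\rank E_n\to\infty$, the algebra $A$ has no non-zero finite-dimensional representation. Hence $a_1,\dots,a_m$ do not generate $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:sharp}]
The pushforward of the trivial complex line bundle along the double cover $S^{d_n}\to\R P^{d_n}$ is $L_n\oplus\C$. We use this in both parts.

(1) Choose points $x_n\in X_n$ such that, for each $j$, the projections of the points $x_n$ with $n\ge j$ are dense in $X_j$. Define $3^n$-sheeted covering maps $p_n\colon Y_n\to X_n$ by letting $Y_0$ be a point and
\[
Y_n:=\bigl(Y_{n-1}\times S^{d_n}\bigr)\sqcup\bigl(p_{n-1}^{-1}(x_{n-1})\times X_n\bigr).
\]
On the first piece, $p_n$ is the product of $p_{n-1}$ and the double cover. On the second, it is the projection onto $X_n$.

Let $E_n$ be the bundle with fibres $\ell^2(p_n^{-1}(x))$. Then
\[
E_n=\bigl(E_{n-1}\otimes(L_n\oplus\C)\bigr)\oplus(E_{n-1})_{x_{n-1}},
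\]
where the last summand is a trivial bundle. This has the form required in Lemma~\ref{lem:obstruction}. Define unital, injective connecting maps
\[
\varphi_n\colon A_{n-1}\to A_n,\qquad\varphi_n(a):=(a\otimes1)\oplus a(x_{n-1}).
\]
Their limit $A$ is a unital, separable AH algebra which is not finitely generated.

To see that $A$ is simple, let $0\neq a\in A_j$. By the choice of the points, there is $n\ge j$ such that the image of $a$ in $A_n$ is non-zero at $x_n$. Its image in $A_{n+1}$ is then non-zero at every point, and hence full. Every non-zero ideal of $A$ meets some $A_j$ non-trivially, so $A$ is simple.

Elements of $A_n$ are continuous fields of matrices indexed by the fibres of $p_n$. The diagonal fields form a Cartan subalgebra $D_n\cong C(Y_n)$. Its normalizers are the fields whose matrices have at most one non-zero entry in each row and each column, and its conditional expectation takes the diagonal part. At every point, $\varphi_n(a)$ is a block diagonal matrix whose three blocks are values of $a$. So $\varphi_n$ preserves diagonals and normalizers, and intertwines the conditional expectations. By \cite[Theorem~1.10]{Li}, an inductive limit of Cartan pairs along injective maps with these three properties is a Cartan pair. Thus $\varinjlim D_n$ is a Cartan subalgebra of $A$.

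(2) Let the $n$th summand of $G:=\bigoplus_{\mathbb N}\Z/2$ act antipodally on the $n$th factor of $Y:=\prod_nS^{d_n}$. This action is free, and
\[
C(Y)\rtimes G=\varinjlim_n\ \bigotimes_{j=1}^n\bigl(C(S^{d_j})\rtimes\Z/2\bigr).
\]
The $n$th algebra in this system is the section algebra of $\End(E_n)$, where now $E_n:=\bigotimes_{j=1}^n(L_j\oplus\C)$. Lemma~\ref{lem:obstruction} applies with $F_n=E_{n-1}$.
\end{proof}

Combining the positive and negative results restricts the dynamical models which the first example can have.

\begin{cor}\label{cor:notcrossed}
Let $A$ be the algebra of Theorem~\ref{intro:sharp}(1). Then every Cartan subalgebra of $A$ has infinite-dimensional spectrum, and $A$ is not isomorphic to any reduced crossed product $C(X)\rtimes_rG$ by a discrete group.
\end{cor}

\begin{proof}
The first assertion follows from Corollary~\ref{cor:simple}(2). Suppose that $A\cong C(X)\rtimes_rG$. As $A$ is separable and simple, $G$ is countable, $X$ is metrizable and the action is minimal. By Theorem~\ref{intro:crossed}, $X$ must be finite. So $A\cong M_n(C^*_r(H))$, where $n=|X|$ and $H$ is a point stabilizer. Since $A$ is nuclear, $H$ is amenable. Then $A$ has an $n$-dimensional representation, which is impossible.
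\end{proof}

\begin{thebibliography}{99}

\bibitem{BCC} B. Bouwen, J. Castillejos and J. Curda, \emph{The generator problem for $C^*$-algebras with comparison}, arXiv:2610.13792.

\bibitem{CGW} J. Curda, J. Gonzales and V. Wu, \emph{Graph $C^*$-algebras are singly generated}, arXiv:2601.01249.

\bibitem{ELNcounter} G. A. Elliott, C. G. Li and Z. Niu, \emph{A simple separable $C^*$-algebra which is not singly generated}, arXiv:2608.13707.

\bibitem{ELNcomparison} G. A. Elliott, C. G. Li and Z. Niu, \emph{On the generators of separable unital $C^*$-algebras}, arXiv:2610.17411.

\bibitem{ELNcrossed} G. A. Elliott, C. G. Li and Z. Niu, \emph{Single generation of transformation group algebras}, arXiv:2610.21037.

\bibitem{Ge} L. Ge, \emph{On ``Problems on von Neumann algebras by R. Kadison, 1967''}, Acta Math. Sin. (Engl. Ser.) \textbf{19} (2003), 619--624.

\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. \textbf{639} (2010), 107--119.

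\bibitem{Gutman} Y. Gutman, \emph{Mean dimension and Jaworski-type theorems}, Proc. Lond. Math. Soc. \textbf{111} (2015), 831--850.

\bibitem{HW} W. Hurewicz and H. Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.

\bibitem{Kumjian} A. Kumjian, \emph{On $C^*$-diagonals}, Canad. J. Math. \textbf{38} (1986), 969--1008.

\bibitem{LNR} C. G. Li, Z. Niu and V. M. Ruzicka, \emph{Villadsen algebras are singly generated}, arXiv:2604.07688.

\bibitem{Li} X. Li, \emph{Every classifiable simple $C^*$-algebra has a Cartan subalgebra}, Invent. Math. \textbf{219} (2020), 653--699.

\bibitem{Ma} X. Ma, \emph{A single generation theorem for simple unital $C^*$-algebras with CPoU and comparison}, arXiv:2610.28478.

\bibitem{OZ} C. L. Olsen and W. R. Zame, \emph{Some $C^*$-algebras with a single generator}, Trans. Amer. Math. Soc. \textbf{215} (1976), 205--217.

\bibitem{OpenAI} OpenAI, \emph{Relative generation and the generator problem for finite factors}, preprint, 2026, \url{https://github.com/openai/math}.

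\bibitem{Ostrand} P. A. Ostrand, \emph{Covering dimension in general spaces}, General Topology and Appl. \textbf{1} (1971), 209--221.

\bibitem{Popa} S. Popa, \emph{Notes on Cartan subalgebras in type $\mathrm{II}_1$ factors}, Math. Scand. \textbf{57} (1985), 171--188.

\bibitem{Renault} J. Renault, \emph{Cartan subalgebras in $C^*$-algebras}, Irish Math. Soc. Bull. \textbf{61} (2008), 29--63.

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem{Shen} J. Shen, \emph{Type $\mathrm{II}_1$ factors with a single generator}, J. Operator Theory \textbf{62} (2009), 421--438.

\bibitem{Szabo} G. Szab\'o, \emph{The Rokhlin dimension of topological $\Z^m$-actions}, Proc. Lond. Math. Soc. \textbf{110} (2015), 673--694.

\bibitem{Thiel} H. Thiel, \emph{The generator rank of $C^*$-algebras}, J. Funct. Anal. \textbf{280} (2021), 108874.

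\bibitem{TW} H. Thiel and W. Winter, \emph{The generator problem for $\mathcal Z$-stable $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{366} (2014), 2327--2343.

\bibitem{Villadsen} J. Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999), 1091--1102.

\end{thebibliography}

\end{document}
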